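\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\len}{\operatorname{length}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title[Rational curves in cubics]{Moduli spaces of rational curves of large degree in cubic threefolds and fourfolds are of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rational curves, Fano variety, Kodaira dimension, Abel-Jacobi map}
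\subjclass[2020]{14H10, 14J45, 14J70, 14E08.}

\begin{document}
\begin{abstract}
We prove that the moduli spaces of rational curves of large degree in any smooth cubic 3-fold or 4-fold are of general type. In particular the Abel-Jacobi map of a cubic 3-fold is not their maximal rationally connected fibration, which answers a question of Harris, Roth and Starr. We also prove general type for del Pezzo 3-folds of degree $1$ and $2$.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth Fano variety and let $R_d(X)$ be the moduli space of smooth rational curves of degree $d$ in $X$. For small $d$ these spaces often recover a basic invariant of $X$. Lines in a cubic 3-fold give its intermediate Jacobian \cite{CG}, while lines and twisted cubics in a cubic 4-fold give hyperk\"ahler manifolds \cite{BD,LLSV}. In contrast, Chung-Hong-Lee \cite{CHL} found only rational varieties for $d\le3$ in linear sections of $Gr(2,5)$. In this paper we ask what happens as $d$ grows.

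For a smooth cubic 3-fold, Harris-Roth-Starr \cite{HRS} asked whether the Abel-Jacobi map $R_d(X)\to J(X)$ is the maximal rationally connected (MRC) fibration, as it is for large symmetric products of a curve. They proved this for $d\le5$. Castravet \cite{Ca} proved the analogous statement in every degree for intersections of two quadrics in $\PP^5$, and Fanelli-Gruson-Perrin \cite{FGP} proved unirationality in every degree for the quintic del Pezzo 3-fold. The paper \cite{HRS} also asks for the MRC quotient when $X$ is a cubic 4-fold. For a general cubic 4-fold, de Jong-Starr \cite{dJS} showed that $R_d(X)$ is not uniruled for odd $d\ge5$, and that its MRC fibers have dimension at most one for even $d\ge6$.

We settle both questions in large degree. For the cubics considered here $R_d(X)$ is irreducible and its curves cover $X$ (\cite{CS}, \cite[Theorem 7.9]{LT}).

\begin{theo}\label{main}(Theorems \ref{thm3} and \ref{thm4})
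Let $X$ be a smooth cubic 3-fold or a smooth cubic 4-fold. Then $R_d(X)$ is of general type for all sufficiently large $d$.
\end{theo}

So $R_d(X)$ is its own MRC quotient, and the hyperk\"ahler constructions above do not continue to large degree. For cubic 3-folds and $d\geq4$ the Abel-Jacobi map is dominant with irreducible general fiber \cite{HRS}. A general fiber of a fibration on a variety of general type is again of general type. Hence we have

\begin{coro}
For a smooth cubic 3-fold $X$ and $d\gg0$, the general fiber of $R_d(X)\to J(X)$ is a variety of general type of dimension $2d-5$. In particular it is not uniruled.
\end{coro}

Smooth del Pezzo 3-folds of Picard number one have degree $1,\dots,5$ \cite{IP}. By \cite{Ca,FGP}, the spaces $R_d(X)$ are uniruled for $d\gg0$ when the degree is $4$ or $5$. Our method covers all the remaining cases.

\begin{theo}\label{main2}(Theorem \ref{thm3})
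Let $X$ be a smooth del Pezzo 3-fold of degree $1$, $2$ or $3$. For $d\gg0$, every irreducible component of $R_d(X)$ whose curves cover $X$ is of general type.
\end{theo}

We do not compute the least degree from which these statements hold.

Starr \cite{St} computed the expected canonical class of the Kontsevich space of a hypersurface. He proposed to deduce general type from its bigness and a study of the singularities. His results on singularities need $d$ to be bounded in terms of $\dim X$. Beheshti \cite{Be}, following \cite{BS}, avoided the singularities by studying the surface swept out by a pencil of rational curves. She proved non-uniruledness for hypersurfaces of degree $k$ in $\PP^N$ with $(N+1)/2\le k\le N-3$, a range which excludes our cubics. From these papers we take the idea of working on a ruled surface and using global generation of a twist of $T_X$.

There are two difficulties. The expected canonical class has a negative coefficient along the divisor of curves with a line attached, and the singularities at non-free curves are unknown. We pay for both with Bogomolov-type inequalities. The main point is to apply them to the subsheaf of the pull-back of $T_X$ generated by logarithmic vector fields on the universal curve.

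In \S\ref{s2} we reduce the theorems to an inequality on ruled surfaces. In \S\ref{s3} we bound the canonical degree from below by global terms and by one local term for each blown-up point of the surface. In \S\ref{s4} we estimate these terms for 3-folds. For cubic 4-folds the global terms just fail to be positive. In \S\ref{s5} we close the gap with a second fundamental form.

\subsection{Notations}
We work over $\CC$. The variety $X$ is one of the smooth hypersurfaces in the table below; the 3-folds among them are the del Pezzo 3-folds of degree at most $3$. We write $n=\dim X$, $\mathrm{Pic}\,X=\mathbb ZH$, $-K_X=rH$ and $\ch_2(T_X)=-\kappa H^2$.
\[
\begin{array}{l|cccc}
X&n&r&\kappa&a\\\hline
\text{sextic in }\PP(1,1,1,2,3)&3&2&10&6\\
\text{quartic in }\PP(1,1,1,1,2)&3&2&4&2\\
\text{cubic in }\PP^4&3&2&2&1\\
\text{cubic in }\PP^5&4&3&3/2&1
\end{array}
\]
The bundle $T_X(aH)$ is globally generated. Indeed, let $w_l$ be the weights and $k$ the degree. The Koszul complex of the partial derivatives makes $T_X$ a quotient of $\bigoplus_{l<l'}\cO_X(w_l+w_{l'}-k)$, and each summand is globally generated after twisting by $aH$. The bundle $T_X$ is slope stable \cite{PW}.

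For a torsion-free sheaf $\cA$ of rank $k$ on a smooth projective surface, put
\[\Delta(\cA)=c_1(\cA)^2/2k-\ch_2(\cA).\]
Constants denoted by $c$, and those implied by $O(1/d)$, depend only on $X$. We write $x\gtrsim y$ for $x\ge y-O(1/d)$. We always assume that $d$ is large.

\section{One-parameter families of rational curves}\label{s2}
Fix a component $M$ of $R_d(X)$ whose curves cover $X$, and let $m=\dim M$. Free curves form a smooth dense open subset of $M$, with tangent space $H^0(N_{C/X})$ at $[C]$.

\subsection{Splitting types}
\begin{lemm}\label{irr}
The evaluation map from the universal curve over $M$ to $X$ has irreducible general fiber.
\end{lemm}
\begin{proof}
By \cite[Theorem 1.3]{BLRT}, a covering component on a smooth Fano 3-fold has this property unless its curves have anticanonical degree $2$ or are contracted by a del Pezzo fibration. Neither happens here.

For cubic 4-folds (cf.\ \cite{Kr}), the Kontsevich space is irreducible \cite{CS}. So the stack of pointed free maps $\PP^1\to X$ of degree $d$ is irreducible, and it is smooth over $X$. It contains the pointed $d$-fold covers of free lines. These have irreducible general fiber over $X$, because the lines through a general point form a smooth complete intersection curve in $\PP^3$. Thus the generic fiber is smooth and connected, and contains a geometrically connected subvariety. It is therefore geometrically irreducible.
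\end{proof}

The next lemma is a form of the Grauert-M\"ulich theorem (cf.\ \cite{PRT}).

\begin{lemm}\label{GM}
Let $\cV$ be a slope semistable bundle on $X$ and let $[C]\in M$ be general. Write $\cV|_C=\bigoplus\cO(d_l)$ with $d_1\ge d_2\ge\cdots$. Then $d_l-d_{l+1}\le1$ for all $l$.
\end{lemm}
\begin{proof}
Suppose $d_s-d_{s+1}\ge2$. Over an open subset of $M$, the first $s$ summands give a subbundle $\cV'$ of the pull-back of $\cV$ to the universal curve. The relative tangent bundle of the evaluation map restricts on $C$ to the kernel of $H^0(N_{C/X})\otimes\cO\to N_{C/X}$, which is a sum of copies of $\cO(-1)$. It has no nonzero map to $\mathcal Hom(\cV',\cV/\cV')|_C$. So $\cV'$ is constant along the fibers of the evaluation map. By Lemma \ref{irr} it descends to a saturated subsheaf of $\cV$. A general free curve misses a given subset of codimension two, so this subsheaf destabilizes $\cV$.
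\end{proof}

\subsection{The ruled surfaces}\label{setup}
Let $M'$ be any normal projective variety birational to $M$. Choose a common open subset $M^\circ$ of $M$ and $M'$ which parameterizes free curves. Normalize the closure of the universal curve in $M'\times X$, and take its minimal resolution over the codimension one points of $M'$. After removing a subset of codimension two from $M'$, we obtain a smooth variety $U$ with morphisms
\[p:U\to M',\qquad \ev:U\to X,\]
where $p$ is flat and projective.

Let $\Sigma$ be the union of those prime divisors $\Sigma_0\subset M'\setminus M^\circ$ for which the general fiber of $p$ over $\Sigma_0$ is singular, or $p^{-1}(\Sigma_0)$ does not dominate $X$. Over the strict henselization at a generic point of $\Sigma$, the family is an iterated blow-up of a $\PP^1$-bundle. So after removing a further subset of codimension two, we may assume that $\Sigma$ is smooth, that $p^{-1}(\Sigma)_{\mathrm{red}}$ has normal crossings with strata smooth over $\Sigma$, and that $p$ is smooth away from $\Sigma$. Then
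\[\cT:=T_U(-\log p^{-1}(\Sigma)_{\mathrm{red}})\longrightarrow p^*T_{M'}(-\log\Sigma)\]
is a surjection of vector bundles.

A \emph{test curve} is a general complete intersection curve $B$ of members of a very ample linear system on the projective variety $M'$. It avoids the removed subsets and meets $\Sigma$ transversely in a set $\Sigma_B$. We get a smooth projective surface $S=p^{-1}(B)$ with morphisms $\pi:S\to B$ and $f:S\to X$. By minimality, $f$ contracts no $(-1)$-curve in a fiber of $\pi$. We write $H$ also for $f^*H$, and put
\[F=f^*T_X,\qquad h=H^2\ \text{ (on $S$)},\qquad \omega=K_{S/B}.\]
With $V=T_{M'}(-\log\Sigma)|_B$, we have an exact sequence
\begin{equation}\label{logseq}
0\to\Theta\to\cT|_S\to\pi^*V\to0,
\end{equation}
where $\Theta$ is the relative logarithmic tangent bundle of $\pi$.

\begin{prop}\label{crit}
Suppose there is $\eta>0$ such that $K_{M'}\cdot B\ge\eta h$ for every model $M'$ and every test curve $B$. Then $M$ is of general type.
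\end{prop}
\begin{proof}
Let $\widetilde M$ be a smooth projective model with a morphism to the Chow variety of $X$. Let $L$ be the pull-back of the Chow polarization, scaled so that its degree on a one-parameter family of curves is the $H^2$-degree of the total surface. It is big and semiample.

Let $t>0$ be a rational number such that $K_{\widetilde M}+tL$ is big. Represent $tL$ by a klt boundary. By \cite[Theorem 1.2]{BCHM} there is a birational contraction $\widetilde M\dashrightarrow M'$ with $M'$ $\mathbb Q$-factorial, such that $P=K_{M'}+tL'$ is nef and $P^m=\vol(K_{\widetilde M}+tL)$. Here $L'$ is the push-forward of $L$, so $h=L'\cdot B$ for test curves on $M'$. Since $P$ is a limit of ample classes, the hypothesis gives
\[P^m\ge K_{M'}\cdot P^{m-1}\ge\eta L'\cdot P^{m-1}.\]
On a common resolution, the Khovanskii-Teissier inequality \cite[\S1.6]{La} gives $L'\cdot P^{m-1}\ge(L^m)^{1/m}(P^m)^{(m-1)/m}$. Hence $\vol(K_{\widetilde M}+tL)\ge\eta^mL^m$.

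By continuity of the volume, this bound also holds at the infimum of all such $t$. As bigness is an open condition, that infimum is $0$ and $K_{\widetilde M}$ is big.
\end{proof}

\subsection{Blown-up points}
Write $\sigma:S\to S_0$ as a composition of blow-ups of points $p_j$ over a $\PP^1$-bundle $S_0\to B$. Let $E_j$ and $C_j$ be the total and the strict transform in $S$ of the exceptional curve of $p_j$. Then $E_j\cdot E_k=-\delta_{jk}$. Put $i_j=H\cdot E_j$. Every $E_j$ contains a $(-1)$-curve, so $i_j\ge1$.

Call $p_j$ \emph{initial} if it is a point of $S_0$. An elementary transformation at an initial point replaces its $i_j$ by $d-i_j$ and keeps the others. Also $i_k\le i_j$ when $p_k$ is infinitely near to $p_j$. Choosing $\sigma$ with $\sum i_j^2$ minimal, we therefore have
\[1\le i_j\le d/2.\]

We call $p_j$ a \emph{satellite} if it is a node of the reduced fiber containing it. Put $\epsilon_j=0$ for satellites and $\epsilon_j=1$ otherwise. With $\omega_0=\sigma^*K_{S_0/B}$ we have $\omega_0^2=0$ and
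\[\omega=\omega_0+\sum E_j,\qquad \Theta=-\omega_0-\sum\epsilon_jE_j.\]
The divisor $H+\sum i_jE_j+\frac d2\omega_0$ comes from $S_0$ and has degree zero on fibers, so its square is zero. This and the Riemann-Roch formula $\deg R\pi_*\cA=\ch_2(\cA)-c_1(\cA)\cdot\omega/2$ give
\begin{equation}\label{num}
H\cdot\omega=-\frac hd+\sum i_j\Big(1-\frac{i_j}d\Big),\qquad \deg R\pi_*\Theta=-\sum\epsilon_j.
\end{equation}
We will also use that
\begin{equation}\label{square}
Y^2=-\sum(Y\cdot E_j)^2\quad\text{for every $\mathbb Q$-divisor $Y$ of degree zero on fibers.}
\end{equation}

Suppose $i_j=1$. We have $0\le H\cdot C_j=i_j-\sum i_k$, where the sum is over the later points $p_k$ lying on the strict transform of the exceptional curve of $p_j$. So there is at most one such point. We call it the \emph{successor} of $p_j$; it has $i_k=1$.

\begin{defi}
We call $E_j$ a \emph{tooth} if $i_j=1$ and neither $p_j$ nor its successor (if there is one) is a satellite.
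\end{defi}

In a tooth no later point is a satellite either. Indeed, if $p_k$ is the successor of $p_j$, then the successor of $p_k$ cannot lie on the exceptional curve of $p_j$, and we argue by induction. Thus, after renumbering, a tooth is a reduced chain $C_1+\dots+C_t$. The curves $C_1,\dots,C_{t-1}$ are contracted by $f$ and have $\Theta\cdot C_k=0$. The last curve $C_t=E_t$ is a $(-1)$-curve with $H\cdot C_t=\Theta\cdot C_t=1$. Each $E_k=C_k+\dots+C_t$ is again a tooth.

\section{A lower bound for the canonical degree}\label{s3}
\subsection{Two inequalities for sheaves}
For integers $k\ge1$ and $g$, put $v_k(g)=s(k-s)/2k$, where $s\equiv g\pmod k$ and $0\le s<k$. This is the minimum of $\frac12\sum(g_l-g/k)^2$ over integers $g_1,\dots,g_k$ with sum $g$. The following is an elementary variant of Moriwaki's relative Bogomolov inequality \cite{Mo} which allows unstable general fibers.

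\begin{lemm}\label{bog}
Fix a semistable bundle $\cV$ of rank $k$ on $X$; the constants may depend on $\cV$. Let $\cA\subset f^*\cV$ be a subsheaf whose quotient is supported on finitely many fibers and has first Chern class $Z_\cA$. There are numbers $\beta_j\ge0$ such that
\[\Delta(\cA)+\frac cd(h+H\cdot Z_\cA)\ge\sum\beta_j,\]
and the following hold.
\begin{enumerate}
\item If $i_j\le2$, then $\beta_j\gtrsim v_k(c_1(\cA)\cdot E_j)$.
\item If $\cV=T_X$ and $E_j$ is the last curve of a tooth and is disjoint from $Z_\cA$, then $\beta_j\gtrsim v_n(r)+1$.
\end{enumerate}
\end{lemm}
\begin{proof}
Split $\cA$ on the generic fiber as $\bigoplus\cO(d_l)$ with $d_l$ non-increasing, and saturate the partial sums. We obtain a filtration $\cA_1\subset\dots\subset\cA_k=\cA$ with quotients $L_l\otimes I_l$, where $L_l$ is a line bundle and $I_l$ is an ideal of finite colength. Let $\ell$ be the sum of the colengths. Put $Y_l=L_l-c_1(\cA)/k$, and let $y_l$ be its degree on fibers. Then $\Delta(\cA)=\ell-\frac12\sum Y_l^2$. Applying \eqref{square} to $Y_l-y_lH/d$ gives
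\[\Delta(\cA)\ge\ell+\frac12\sum_j\sum_l\Big(Y_l\cdot E_j-\frac{y_li_j}d\Big)^2-\frac1d\sum_ly_lY_l\cdot H.\]

Since $\sum Y_l=0$, we have
\[\sum_ly_lY_l\cdot H=\sum_{s<k}(y_s-y_{s+1})\Big(c_1(\cA_s)-\frac skc_1(\cA)\Big)\cdot H.\]
Here $0\le y_s-y_{s+1}\le1$ by Lemma \ref{GM}. The bundle $\cV$ is a subbundle of a direct sum of copies of some $\cO_X(cH)$, so $c_1(\cA_s)\cdot H\le sch$. Also $c_1(\cA)=f^*c_1(\cV)-Z_\cA$. Hence the sum is at most $c(h+H\cdot Z_\cA)$.

Let $\beta_j$ be the $j$-th term of the double sum, including the factor $\frac12$. If $E_j$ is the last curve of a tooth, add to $\beta_j$ the part of $\ell$ supported on $E_j$. Such curves are disjoint, so the asserted inequality holds. The $y_l$ are bounded, so (1) follows from the triangle inequality.

In case (2) we have $c_1(\cA)\cdot E_j=r<n$. If some $I_l$ is nontrivial on $E_j$, the claim follows as in (1). Otherwise $\cA=F$ near $E_j$, and $F|_{E_j}$ is filtered by the $L_l|_{E_j}$. It receives a nonzero map from $T_{E_j}=\cO(2)$, so some $g_l=L_l\cdot E_j$ is at least $2$. Then $\sum g_l^2\ge r+2$, and $\frac12\sum(g_l-r/n)^2\ge v_n(r)+1$.
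\end{proof}

\begin{lemm}\label{gg}
Let $Q$ be a quotient of $\cO_S^{\oplus N}$ supported on finitely many fibers, and let $Z=c_1(Q)$. Then
\[\ch_2(Q)\ge\frac12\sum|Z\cdot E_j|\quad\text{and}\quad\ch_2(Q)\ge-Z^2/2N\ge0.\]
\end{lemm}
\begin{proof}
Intersect the kernel with a full flag of trivial subbundles. The graded pieces are of the form $\cO(-Z_l)\otimes I_l$, with $Z_l$ vertical, $\sum Z_l=Z$ and $I_l$ of finite colength. By \eqref{square},
\[\ch_2(Q)\ge-\frac12\sum_lZ_l^2=\frac12\sum_j\sum_l(Z_l\cdot E_j)^2.\]
Now use $x^2\ge|x|$ for integers, and the Cauchy-Schwarz inequality.
\end{proof}

\subsection{The sheaf generated by logarithmic vector fields}
Let $G_0\subset F$ be the image of $d\ev:\cT|_S\to F$. The map $\ev$ is smooth over $M^\circ$. Together with the definition of $\Sigma$, this shows that the one-dimensional part of the support of $F/G_0$ lies over $\Sigma_B$.

Call a sheaf $G$ with $G_0\subset G\subset F$ \emph{admissible} if $\chi(G/G_0)\ge0$ and $G=G_0$ near the smooth fibers of $\pi$. For such a sheaf put
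\[Q=F/G,\qquad Z=c_1(Q),\qquad q=\ch_2(Q(aH)),\qquad u_j=Z\cdot E_j.\]
For $b\in\Sigma_B$, let $z_b\ge0$ be the multiplicity in $Z$ of the strict transform of the fiber of $S_0$ over $b$. We record three facts.
\begin{itemize}
\item If $\pi^{-1}(b)$ is smooth, then $z_b\ge1$. Indeed $\cT$ is tangent to the corresponding divisor of $U$, which does not dominate $X$.
\item If $p_j$ is initial and lies over $b$, then $u_j=z_b-\operatorname{mult}_{C_j}Z$.
\item In a tooth, $u_k=\operatorname{mult}_{C_{k-1}}Z-\operatorname{mult}_{C_k}Z$ for $k\ge2$.
\end{itemize}
By Lemmas \ref{bog} and \ref{gg},
\begin{equation}\label{two}
\Delta':=\Delta(G)+\frac cd(h+H\cdot Z)\ge\sum\beta_j,\qquad q\ge\frac12\sum|u_j|.
\end{equation}
From now on $\beta_j$ refers to $G$. Note that $c_1(G)\cdot E_j=ri_j-u_j$. For $0\le\lambda\le1$ define
\[\xi(\lambda)=(1-\lambda)\kappa-\frac{\lambda r^2}{2n},\qquad\zeta(\lambda)=\frac{\lambda r}n-(1-\lambda)a.\]

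\begin{prop}\label{basic}
For every admissible $G$ and $0\le\lambda\le1$,
\begin{align*}
K_{M'}\cdot B\ge{}&\xi(\lambda)h+\zeta(\lambda)H\cdot Z+\lambda\Delta'+(1-\lambda)q-O(1/d)(h+H\cdot Z)\\
&+\sum_j\Big(\frac{ri_j}2\Big(1-\frac{i_j}d\Big)-\epsilon_j-\frac{u_j}2+\frac{\lambda u_j^2}{2n}\Big)+\sum_{b\in\Sigma_B}(z_b-1).
\end{align*}
\end{prop}
\begin{proof}
By \eqref{logseq}, $G_0/\Theta$ is a quotient of $\pi^*V$. Hence $R^1\pi_*(G_0/\Theta)=0$. At a general point $[C]\in B$, the map $V\to\pi_*(G_0/\Theta)$ is the isomorphism $T_{M,[C]}\cong H^0(N_{C/X})$. Using admissibility and \eqref{num}, we get
\[\deg V\le\deg R\pi_*G_0-\deg R\pi_*\Theta\le\deg R\pi_*G+\sum\epsilon_j.\]
Since $\deg V=-K_{M'}\cdot B-\#\Sigma_B$, this says
\[K_{M'}\cdot B\ge-\ch_2(G)+\tfrac12(rH-Z)\cdot\omega-\sum\epsilon_j-\#\Sigma_B.\]
We have $Z\cdot\omega=-2\sum z_b+\sum u_j$, and $H\cdot\omega$ is given by \eqref{num}. The definitions of $\Delta(G)$ and $q$, together with \eqref{square}, give two expressions for $-\ch_2(G)$:
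\begin{align*}
-\ch_2(G)&=\Delta(G)-\frac{r^2}{2n}h+\frac rnH\cdot Z+\frac1{2n}\sum u_j^2,\\
-\ch_2(G)&=\kappa h+q-aH\cdot Z.
\end{align*}
Add them with weights $\lambda$ and $1-\lambda$.
\end{proof}

\section{Del Pezzo 3-folds}\label{s4}
In this section $n=3$ and $r=2$.

\begin{theo}\label{thm3}
If $X$ is a smooth del Pezzo 3-fold of degree at most $3$ and $d\gg0$, then $M$ is of general type.
\end{theo}

The theorem is obtained from the following four lemmas. Let $\delta$ be the number of indices $j$ with $i_j=1$.

\begin{lemm}\label{lines}
We have $\delta\le(\tau+O(1/d))h$, where $\tau=32,\,14,\,5/3$ for $H^3=1,2,3$ respectively.
\end{lemm}
\begin{proof}
For $H^3=1,2$, apply Lemma \ref{bog} to $\cA=F$. Here $\Delta(F)=(\kappa+\frac23)h$ and $v_3(2)=\frac13$.

For the cubic take $\cV=T_{\PP^4}(-1)|_X$. Its dual is a subbundle of a trivial bundle and has no sections. So every nonzero subsheaf of the dual has $c_1\le-H$, and $\cV$ is stable. Apply Lemma \ref{bog} to $\cA=f^*\cV$, with $\Delta(\cA)=\frac58h$ and $v_4(1)=\frac38$.
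\end{proof}

We now choose $G$. Call a tooth $C_1+\dots+C_t$ \emph{special} if its first point is initial and $C_1$ is a connected component, of multiplicity one, of $c_1(F/G_0)$. Then $F/G_0$ has a direct summand $Q'$ with support $C_1$, namely its part on that connected component of the support. Let $G\supset G_0$ be the preimage in $F$ of the sum of these summands over all special teeth.

\begin{lemm}
The sheaf $G$ is admissible.
\end{lemm}
\begin{proof}
We show that $\chi(Q')\ge0$. If $f$ contracts $C_1$, then $Q'$ modulo its subsheaf of finite length is a globally generated line bundle on $C_1$, and we are done.

Otherwise $H\cdot C_1=1$. Let $D$ be the local branch of $p^{-1}(\Sigma)$ along $C_1$. The map $\cT|_{C_1}\to F|_{C_1}$ factors through $T_D|_{C_1}$ and has generic rank $2$. So $\ev(D)$ is a surface. Let $Y$ be a resolution of its closure. Since $B$ is general, $C_1$ is a general member of a family of curves covering $Y$, and $D\dashrightarrow Y$ is defined along $C_1$. Hence $Q'$ surjects onto the cokernel of the injection $T_Y|_{C_1}\to F|_{C_1}$, with kernel of finite length. This gives $\chi(Q')\ge3+K_Y\cdot C_1$.

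If $-K_Y\cdot C_1\ge4$, then $C_1$ moves in $Y$ with two general points fixed. By bend and break \cite[II.5]{Ko} its image in $X$ would degenerate to a reducible or nonreduced cycle. This is impossible in $H$-degree one.
\end{proof}

\begin{lemm}\label{tooth}
If $E_j$ is a tooth, then $u_j\le1$.
\end{lemm}
\begin{proof}
If $E_j$ is contained in a special tooth, then $u_j=0$. Otherwise $G=G_0$ near $E_j=C_1+\dots+C_t$. By \eqref{logseq} each $\cT|_{C_k}$ is nef, and $\wedge^3\cT|_{C_k}\to\det G|_{C_k}$ is nonzero. So $c_1(G)\cdot C_k\ge0$.

As $f$ is nonconstant on $C_t$, the image of $\Theta$ is part of a basis of $G$ at the generic point of $C_t$. Hence $\Theta\otimes\wedge^2\pi^*V\to\det G$ is nonzero on $C_t$, and $c_1(G)\cdot C_t\ge1$. Thus $2-u_j=c_1(G)\cdot E_j\ge1$.
\end{proof}

Choose constants $\lambda$ and $\gamma$ as follows.
\[
\begin{array}{c|cc|ccc}
H^3&\lambda&\gamma&\xi(\lambda)&\gamma\tau&\zeta(\lambda)\\\hline
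1&12/13&1/300&2/13&8/75&2/13\\
2&4/5&1/100&4/15&7/50&2/15\\
3&2/3&1/8&2/9&5/24&1/9
\end{array}
\]
In each case
\begin{equation}\label{const}
\xi(\lambda)>\gamma\tau,\qquad\zeta(\lambda)>0,\qquad\tfrac43\lambda+\gamma>1.
\end{equation}
Put $\gamma_j=\gamma$ if $i_j=1$ and $\gamma_j=0$ otherwise. Define
\[w_j=i_j\Big(1-\frac{i_j}d\Big)-\epsilon_j+\gamma_j+\phi_j,\qquad
\phi_j=-\frac{u_j}2+\frac{\lambda u_j^2}6+\lambda\beta_j+\frac{(1-\lambda)|u_j|}2.\]

\begin{lemm}\label{local3}
For $d\gg0$ and every $b\in\Sigma_B$, we have $z_b+\sum_{p_j\mapsto b}w_j\ge1$.
\end{lemm}
\begin{proof}
For $u_j\ge0$ we have $\phi_j=\lambda(u_j(u_j-3)/6+\beta_j)$. Using Lemma \ref{bog} (1) in the last two cases below, we find
\begin{itemize}
\item $\phi_j\ge-\lambda/3$ always, and $\phi_j\ge0$ if $u_j\le0$;
\item $\phi_j\ge1-\lambda/3$ if $u_j=-1$, and $\phi_j\ge2-\lambda/3$ if $u_j\le-2$;
\item $\phi_j\gtrsim\lambda/3$ if $u_j=0$ and $i_j\le2$;
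\item $\phi_j\gtrsim0$ if $u_j=i_j=1$.
\end{itemize}
Recall also that $i(1-i/d)$ is increasing for $i\le d/2$.

Pair each non-satellite point with $i_j=1$ with its successor whenever the successor is a satellite. Leave all other points single. If $i_j\ge2$ or $p_j$ is a satellite, then $w_j\gtrsim1-\lambda/3$. A pair contributes $\gtrsim1-2\lambda/3$. For the remaining points $E_j$ is a tooth, and $w_j\gtrsim\gamma$ by Lemma \ref{tooth}. So for $d\gg0$ every pair and every single point contributes a positive amount. This proves the lemma when $z_b\ge1$.

Suppose $z_b=0$. Then the fiber is singular, and we choose an initial point $p_j$ in it. We have $u_j\le0$. If $i_j\ge3$, then $w_j\gtrsim2$. If $i_j=2$, then $w_j\gtrsim1+\lambda/3$. If $i_j=1$ and $p_j$ belongs to a pair, the pair contributes
\[\gtrsim(\lambda/3+\gamma)+(1-\lambda/3+\gamma)>1.\]

It remains to treat the case in which $E_j=C_1+\dots+C_t$ is a tooth. If $Z$ contains none of the $C_k$, then $C_t$ is disjoint from $Z$. Lemma \ref{bog} (2) and \eqref{const} then give $w_t\gtrsim\frac43\lambda+\gamma>1$.

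Otherwise the first nonzero term of $u_1,\dots,u_t$ is negative. For $u_k\le-2$, $u_k=-1$, $u_k=0$ we have respectively
\[w_k\gtrsim2-\lambda/3,\qquad w_k\gtrsim1-\lambda/3+\gamma,\qquad w_k\gtrsim\lambda/3+\gamma.\]
So the tooth contributes more than $1$ unless $(u_1,\dots,u_t)=(-1,1,\dots,1)$. As $Z$ is effective, this sequence must be $(-1)$ or $(-1,1)$. In both cases $C_1$ is a reduced connected component of $Z$. This is excluded by the choice of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Insert \eqref{two} into Proposition \ref{basic}, and add and subtract $\gamma\delta=\sum\gamma_j$. By Lemmas \ref{lines} and \ref{local3},
\[K_{M'}\cdot B\ge\big(\xi(\lambda)-\gamma\tau-O(1/d)\big)h+\big(\zeta(\lambda)-O(1/d)\big)H\cdot Z.\]
The constants do not depend on $M$, $M'$ or $B$. By \eqref{const}, Proposition \ref{crit} applies for $d\gg0$.
\end{proof}

\section{Cubic 4-folds}\label{s5}
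In this section $X\subset\PP^5$ is a smooth cubic and $G=G_0$.

\begin{theo}\label{thm4}
For $d\gg0$, the space $R_d(X)$ is of general type.
\end{theo}

Here
\[\xi(\lambda)=\tfrac38(4-7\lambda),\qquad\zeta(\lambda)=\tfrac14(7\lambda-4),\]
so no $\lambda$ makes both coefficients positive. We will show that $H\cdot Z$ is controlled by $\Delta'$ and $q$ (Proposition \ref{gain}). This allows $\zeta(\lambda)$ to be slightly negative.

\subsection{The second fundamental form}
The bundle $T_X(H)=\Omega^3_X(4H)$ is generated by the $15$-dimensional space $W=\wedge^4(\CC^6)^\vee$. For $0\ne\Pi\in W^\vee$, let $Y_\Pi\subset X$ be the zero scheme of $\Pi$ on the kernel of $W\otimes\cO_X\to T_X(H)$.

\begin{lemm}\label{gauss}
We have $\dim Y_\Pi\le1$. If $\Pi$ and $\Pi'$ are linearly independent, then $Y_\Pi\cap Y_{\Pi'}$ is finite.
\end{lemm}
\begin{proof}
A point $x$ lies in $Y_\Pi$ exactly when $\Pi$ is the Pl\"ucker vector of a 3-plane through $x$ contained in the tangent hyperplane of $X$ at $x$. So the Gauss map sends $Y_\Pi$ into a line, and sends $Y_\Pi\cap Y_{\Pi'}$ to at most one point. The Gauss map of a smooth cubic is finite.
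\end{proof}

The $Y_\Pi$ form a bounded family. So there is an upper bound $m_0$ for their multiplicities along one-dimensional components.

On $U$, let $\cG\subset\ev^*T_X$ be the image of $\cT$. Let $\cK\subset W\otimes\cO_U$ be the reflexive hull of the kernel of $W\otimes\cO_U\to(\ev^*T_X/\cG)(H)$, and let $\mathcal Q=(W\otimes\cO_U)/\cK$. Vector fields act on $W\otimes\cO_U$ by differentiating the second factor. This gives an $\cO_U$-linear map
\[\cT\otimes\cK\to\mathcal Q,\qquad\theta\otimes s\mapsto\theta(s)\bmod\cK.\]

Suppose $\theta\in\cT$ satisfies $d\ev(\theta)=0$. Then $\theta$ acts naturally on the pull-back of any bundle from $X$, compatibly with $W\otimes\cO_U\to\ev^*T_X(H)$. We have $\theta(d\ev(\theta'))=d\ev([\theta,\theta'])$, and $\cT$ is closed under brackets. So $\theta$ preserves $\cG$, and hence $\cK$. The map above therefore descends to
\[\mathrm{II}:\cG\otimes\cK\to\mathcal Q.\]
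Let $\mathcal Q_1$ be its image.

\begin{lemm}\label{length}
Let $D$ be a component of $p^{-1}(\Sigma)$ with $\dim\ev(D)>0$. At the generic point of $D$ we have $\len\mathcal Q\le c\cdot\len\mathcal Q_1$.
\end{lemm}
\begin{proof}
Let $R=\cO_{U,D}$, with uniformizer $t$ and valuation $\nu$. The stalk of $\cT$ consists of the derivations of $R$ preserving $tR$. We first observe:

\smallskip
$(*)$ If $\mu\ge1$ and $\theta(\varphi)\in t^\mu R$ for all $\theta\in\cT$, then $\varphi\in\CC+t^\mu R$.
\smallskip

\noindent Indeed, the residue of $\varphi$ is killed by all derivations of $\CC(D)$, so it is a constant, which we subtract. The derivation $t\,\partial/\partial t$ preserves the order of every nonzero element of $tR$. This proves $(*)$.

Choose a basis $e_1,\dots,e_{15}$ of $W\otimes R$ such that $e_5,\dots,e_{15}$ span the kernel of the map to $\ev^*T_X(H)$, and $\cK$ has basis $t^{\alpha_l}e_l$ with
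\[\alpha_1\ge\dots\ge\alpha_4\ge0=\alpha_5=\dots=\alpha_{15}.\]
Let $s=\len\mathcal Q_1$. Then $t^s\theta(\cK)\subset\cK$ for all $\theta\in\cT$.

Suppose that $\mu:=\alpha_k-\alpha_{k+1}-s\ge1$ for some $k\le4$. Put $\cW=\langle e_l:l>k\rangle$. For $l>k$ we have $t^{s+\alpha_l}\theta(e_l)\in\cK$. Therefore
\[\theta(\cW)\subset\cW+t^\mu(W\otimes R).\]
In a suitable constant basis of $W$, the summand $\cW$ is the graph of a matrix over $R$. Its entries satisfy the hypothesis of $(*)$. So $\cW\equiv W_0\otimes R$ modulo $t^\mu$, for a subspace $W_0\subset W$ of codimension $k$.

Now $\cW$ contains $e_5,\dots,e_{15}$. Hence for every nonzero $\Pi\in W_0^\perp$, the ideal of $Y_\Pi$ has valuation at least $\mu$. In particular $Y:=\overline{\ev(D)}$ lies in all these $Y_\Pi$. By Lemma \ref{gauss}, $k=1$ and $Y$ is a one-dimensional component of $Y_\Pi$.

Let $x_1,x_2,x_3$ be a regular system of parameters of $\cO_{X,Y}$. Each $x_l^{m_0}$ lies in the ideal of $Y_\Pi$, so $\nu(x_l)\ge\mu/m_0$. We also have $\nu(\theta(x_l))\ge\nu(x_l)$ for $\theta\in\cT$. The $dx_l$ are part of a local basis of $\Omega_X$. They therefore define a surjection from $\ev^*T_X/\cG$ onto $(R/t^{\lceil\mu/m_0\rceil})^{\oplus3}$. Thus $\mu\le m_0\alpha_3$.

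We conclude that in all cases $\alpha_k-\alpha_{k+1}\le s$ for $k=2,3,4$, and $\alpha_1-\alpha_2\le s+m_0\alpha_3$. So $\len\mathcal Q\le4\alpha_1\le4(4+2m_0)s$.
\end{proof}

\begin{prop}\label{gain}
There is a constant $c_0>0$, depending only on $X$, such that
\[H\cdot Z\le c_0(\Delta'+q)+O(1/d)(h+H\cdot Z).\]
\end{prop}
\begin{proof}
Since $B$ is general, restriction to $S$ preserves the exactness of the finitely many sequences used above. Thus $\cG|_S=G$, and $\overline Q=\mathcal Q|_S$ is the quotient of $Q(H)$ by a subsheaf of finite length. The sheaf $K=\cK|_S$ is locally free of rank $15$, since a reflexive sheaf on $U$ is locally free outside codimension three.

Let $Q_1=\mathcal Q_1|_S\subset\overline Q$ and $Z_1=c_1(Q_1)\le Z$. If a component $C$ of $Z$ has $H\cdot C>0$, the divisor of $U$ through it has positive-dimensional image in $X$. So Lemma \ref{length} gives
\begin{equation}\label{ZZ}
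H\cdot Z\le c\,H\cdot Z_1.
\end{equation}
Lemma \ref{gg}, applied to $Q(H)$ and to $\overline Q/Q_1$, gives
\[-Z^2\le30q,\qquad\ch_2(Q_1)\le\ch_2(\overline Q)\le q.\]
Moreover $\Delta(K)=Z^2/30+\ch_2(\overline Q)\le q$.

The sheaf $G\otimes K$ has rank $60$ and first Chern class $45H-19Z$, and
\[\Delta(G\otimes K)=15\Delta(G)+4\Delta(K)\le15\Delta'+4q.\]
Let $\cA$ be the kernel of $\mathrm{II}:G\otimes K\to Q_1$. Then
\[\Delta(\cA)=\Delta(G\otimes K)+\ch_2(Q_1)-\frac34H\cdot Z_1+\frac{(Z_1+19Z)^2-361Z^2}{120}.\]
Vertical divisors have non-positive square, so the last term is at most $91q$.

Finally $\cA\subset F\otimes W=f^*T_X^{\oplus15}$, with $Z_\cA=19Z+Z_1\le20Z$. Lemma \ref{bog} gives $\Delta(\cA)\ge-O(1/d)(h+H\cdot Z)$. Hence
\[\tfrac34H\cdot Z_1\le15\Delta'+96q+O(1/d)(h+H\cdot Z).\]
Combining this with \eqref{ZZ} proves the proposition.
\end{proof}

\subsection{The local terms}
Let $\frac{11}{20}\le\lambda<\frac47$ and define
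\[w_j=\frac{3i_j}2\Big(1-\frac{i_j}d\Big)-\epsilon_j-\frac{u_j}2+\frac{\lambda u_j^2}8+\frac{\beta_j}2+\frac{|u_j|}5.\]

\begin{lemm}\label{local4}
For $d\gg0$ and every $b\in\Sigma_B$, we have $z_b+\sum_{p_j\mapsto b}w_j\ge1$.
\end{lemm}
\begin{proof}
For $u\ge0$ we have $-\frac3{10}u+\frac1{16}u^2\ge-\frac9{25}$. It follows that $w_j\gtrsim\frac7{50}$ for all $j$. So all $w_j$ are positive, and we may assume $z_b=0$. Moreover,
\begin{itemize}
\item $w_j\gtrsim\frac{57}{50}$ if $i_j\ge2$ or $p_j$ is a satellite;
\item $w_j\gtrsim\frac65$ if $u_j<0$.
\end{itemize}
We may therefore assume that no such point lies over $b$. The fiber is singular, and an initial point in it gives a tooth $C_1+\dots+C_t$ with all $u_k\ge0$. Since $z_b=0$, the multiplicities of $Z$ along this chain all vanish. By Lemma \ref{bog} (2), $\beta_t\gtrsim\frac{11}8$. Hence $w_t\gtrsim\frac12+\frac{11}{16}>1$.
\end{proof}

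\begin{proof}[Proof of Theorem \ref{thm4}]
In Proposition \ref{basic}, apply \eqref{two} to the parts $\frac12\Delta'$ and $\frac25q$ of the terms $\lambda\Delta'$ and $(1-\lambda)q$. The remaining coefficients $\lambda-\frac12$ and $\frac35-\lambda$ are at least $\frac1{35}$, and $\Delta',q\ge0$. By Lemma \ref{local4} and Proposition \ref{gain},
\begin{align*}
K_{M'}\cdot B&\ge\xi(\lambda)h+\zeta(\lambda)H\cdot Z+\tfrac1{35}(\Delta'+q)-O(1/d)(h+H\cdot Z)\\
&\ge\big(\xi(\lambda)-O(1/d)\big)h+\Big(\zeta(\lambda)+\frac1{35c_0}-O(1/d)\Big)H\cdot Z.
\end{align*}
Fix $\lambda<\frac47$ so close to $\frac47$ that $\zeta(\lambda)+1/(35c_0)>0$. Then $\xi(\lambda)>0$, and Proposition \ref{crit} applies for $d\gg0$.
\end{proof}

Theorems \ref{thm3} and \ref{thm4} together give Theorems \ref{main} and \ref{main2}.

\begin{thebibliography}{BCHM}
\bibitem[BD]{BD} A. Beauville and R. Donagi, \emph{La vari\'et\'e des droites d'une hypersurface cubique de dimension 4}, C. R. Acad. Sci. Paris \textbf{301} (1985).
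\bibitem[Be]{Be} R. Beheshti, \emph{Nonuniruledness results for spaces of rational curves in hypersurfaces}, Algebra Number Theory \textbf{6} (2012), 669--687.
\bibitem[BLRT]{BLRT} R. Beheshti, B. Lehmann, E. Riedl and S. Tanimoto, \emph{Moduli spaces of rational curves on Fano threefolds}, Adv. Math. \textbf{408} (2022); arXiv:2010.06795.
\bibitem[BS]{BS} R. Beheshti and J. Starr, \emph{Rational surfaces in index-one Fano hypersurfaces}, J. Algebraic Geom. \textbf{17} (2008), 255--274.
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.
\bibitem[Ca]{Ca} A.-M. Castravet, \emph{Rational families of vector bundles on curves}, Internat. J. Math. \textbf{15} (2004).
\bibitem[CHL]{CHL} K. Chung, J. Hong and S. Lee, \emph{Geometry of moduli spaces of rational curves in linear sections of Grassmannian $Gr(2,5)$}, J. Pure Appl. Algebra \textbf{222} (2018).
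\bibitem[CG]{CG} H. Clemens and P. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. \textbf{95} (1972), 281--356.
\bibitem[CS]{CS} I. Coskun and J. Starr, \emph{Rational curves on smooth cubic hypersurfaces}, Int. Math. Res. Not. (2009), 4626--4641.
\bibitem[dJS]{dJS} A. J. de Jong and J. Starr, \emph{Cubic fourfolds and spaces of rational curves}, Illinois J. Math. \textbf{48} (2004), 415--450.
\bibitem[FGP]{FGP} A. Fanelli, L. Gruson and N. Perrin, \emph{Rational curves on $V_5$ and rational simple connectedness}, arXiv:1901.06930.
\bibitem[HRS]{HRS} J. Harris, M. Roth and J. Starr, \emph{Abel-Jacobi maps associated to smooth cubic threefolds}, arXiv:math/0202080.
\bibitem[IP]{IP} V. Iskovskikh and Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
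\bibitem[Kr]{Kr} A. Krishna, \emph{Pointed evaluation fibers of rational curves on del Pezzo manifolds}, arXiv:2606.30605.
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem[LT]{LT} B. Lehmann and S. Tanimoto, \emph{Geometric Manin's conjecture and rational curves}, Compos. Math. \textbf{155} (2019).
\bibitem[LLSV]{LLSV} C. Lehn, M. Lehn, C. Sorger and D. van Straten, \emph{Twisted cubics on cubic fourfolds}, J. Reine Angew. Math. \textbf{731} (2017).
\bibitem[Mo]{Mo} A. Moriwaki, \emph{Relative Bogomolov's inequality and the cone of positive divisors on the moduli space of stable curves}, J. Amer. Math. Soc. \textbf{11} (1998).
\bibitem[PRT]{PRT} A. Patel, E. Riedl and D. Tseng, \emph{Moduli of linear slices of high degree varieties}, Algebra Number Theory \textbf{18} (2024).
\bibitem[PW]{PW} T. Peternell and J. Wi\'sniewski, \emph{On stability of tangent bundles of Fano manifolds with $b_2=1$}, J. Algebraic Geom. \textbf{4} (1995).
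\bibitem[St]{St} J. Starr, \emph{The Kodaira dimension of spaces of rational curves on low degree hypersurfaces}, arXiv:math/0305432.
\end{thebibliography}
\end{document}
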